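\documentclass[12pt]{amsart}
\usepackage{amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{pro}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\pr}{\mathbb P}
\newcommand{\ex}{\mathbb E}
\newcommand{\X}{\mathbb X}
\newcommand{\G}{\mathcal G}
\newcommand{\I}{\mathcal I}
\newcommand{\T}{\mathcal T}
\newcommand{\ep}{\varepsilon}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title{The number of sign changes of short quadratic character sums}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 11L40; Secondary 11K65, 60J55}
\keywords{Real characters, sign changes, local time, bounded independence}

\begin{abstract}
We determine the exponent in the number of sign changes of short real character sums. There is an absolute constant $c>0$ such that, if $N\to\infty$ and $N\le\exp((\log X)^c)$, then for almost all fundamental discriminants $|D|\le X$ the partial sums of $\chi_D$ change sign $N^{1/2+o(1)}$ times on $[1,N]$. The same holds for the Legendre symbol modulo almost all primes.

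In particular, a typical real character sum changes sign at least $\exp(\frac13(\log|D|)^c)$ times in a period. The previous lower bound, due to Klurman, Lamzouri and Munsch, was of order $\log\log|D|/\log\log\log\log|D|$.

The proof is unconditional. We show that the local time of the character sum is stable across scales, using only tests that can be transferred from random multiplicative functions to characters.
\end{abstract}

\maketitle

\section{Introduction}

The aim of this paper is to count the sign changes of the partial sums
\[S_f(t)=\sum_{n\le t}f(n)\]
of a typical real Dirichlet character. For $f$ with values in $\{-1,0,1\}$, let $V_f(N)$ be the number of sign changes in the sequence $(S_f(n))_{n\le N}$, with zero terms deleted. We also put
\[M_f(N)=\max_{a\in\mathbb Z}\#\{n\le N:S_f(n)=a\}.\]
Every sign change passes through zero, so $V_f(N)\le M_f(N)$.

\subsection{Sign changes of character sums}

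Let $\chi_D$ be the real primitive character attached to a fundamental discriminant $D$. If $S_{\chi_D}$ is never negative, then $L(s,\chi_D)$ has no positive zero. Positivity criteria of this kind go back to Fekete and Chowla. Baker and Montgomery \cite{BM} showed that the criterion fails for almost all $D$, and Kalmynin \cite{Ka} gave a quantitative version for prime moduli.

Klurman, Lamzouri and Munsch \cite{KLM} took up the problem of counting the sign changes. Writing $\log_k$ for the iterated logarithm, they proved that for fixed $0<\alpha<1/20$ and almost all $D$ there are $\gg\log_2|D|/\log_4|D|$ of them in the interval
\begin{equation}\label{range}
\big[\exp((\log|D|)^{\alpha/100}),\ \exp((\log|D|)^{\alpha})\big].
\end{equation}
As far as we know, this is the best lower bound in the literature, even for a full period. The bounds in the literature for random multiplicative functions are of similar size. After the work in \cite{AHZ}, \cite{GH} and \cite{KLM}, Gou and Xu \cite{GX} recently proved that almost surely $V_f(N)\gg\log_2N$. A simple random walk of length $N$, on the other hand, changes sign about $\sqrt N$ times.

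\begin{center}
\textbf{Question.} Does a typical real character sum change sign\\ as often as a random walk?
\end{center}

Our main result shows that short sums do.

\begin{thm}\label{main}
There is an absolute constant $c>0$ with the following property. Fix $\ep>0$, and let $N=N(X)\to\infty$ with $N\le\exp((\log X)^c)$. Then for all but $o(X)$ fundamental discriminants $|D|\le X$ we have
\[N^{1/2-\ep}\le V_{\chi_D}(N)\le M_{\chi_D}(N)\le N^{1/2+\ep}.\]
The same inequalities hold for the Legendre symbol $(\frac\cdot p)$ for all but $o(\pi(X))$ primes $p\le X$.
\end{thm}

Since $\log|D|\sim\log X$ for almost all $|D|\le X$, we obtain the following.

\begin{cor}
Fix $0<\alpha\le c$. For almost all fundamental discriminants $D$, the number of sign changes of $S_{\chi_D}$ in the interval \eqref{range} is
\[\exp\big((\tfrac12+o(1))(\log|D|)^{\alpha}\big).\]
\end{cor}

\begin{rem}\
\begin{itemize}
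\item The constant $c$ produced by the proof is small, and we have not tried to optimize it. Unlike \cite{KLM}, we give no rate for the exceptional set.
\item One expects $|D|^{1/2+o(1)}$ sign changes over a full period. We do not prove this. Our method requires $\log X$ to exceed a power of $\log N$.
\end{itemize}
\end{rem}

\subsection{Multiplicative functions with limited independence}

We use only one property of the family of characters, namely a large sieve inequality. Let $q\ge1$, let $\mathcal P$ be the set of primes $p\le N$ not dividing $q$, and put $\Omega=\{\pm1\}^{\mathcal P}$. We regard $f\in\Omega$ as a completely multiplicative function which vanishes at the primes outside $\mathcal P$. Let $\pr$ be the uniform probability measure on $\Omega$, with expectation $\ex$. We call a measure $\pr^*$ on $\Omega$ \emph{$k$-dominated} if
\[\int_\Omega|Q|^2\,d\pr^*\le\ex|Q|^2\]
for every polynomial $Q$ of degree at most $k$ in the variables $f(p)$. Its total mass may be less than $1$.

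\begin{thm}\label{general}
There is an absolute constant $C$ with the following property. Fix $\ep>0$, let $N\to\infty$ through powers of two, and suppose that $\omega(q)\le2\log\log N$. If $\pr^*$ is $(\log N)^C$-dominated, then
\[N^{1/2-\ep}\le V_f(N)\le M_f(N)\le N^{1/2+\ep}\]
outside a set of $\pr^*$-measure $o(1)$, uniformly in $q$ and $\pr^*$.
\end{thm}

\section{Outline of the proofs}

\subsection{Proof ideas of Theorem \ref{general}}

The arguments of \cite{BM} and \cite{KLM} detect sign changes of $S=S_f$ through those of a Laplace transform. We work with $S$ itself. The obstacle is that a comparison with the random model locates $S(n)$ only to within $\sqrt n/(\log N)^{O(1)}$, whereas almost all sign changes take place on far smaller scales. For a bump function $\phi$ we therefore study the local time at resolution $h$,
\[\ell(h)=\frac1{h\sqrt x}\sum_{x<n\le2x}\phi\Big(\frac{S(n)}h\Big),\]
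and let $h$ decrease by one factor of two at a time.

Let $L$ be a large power of $\log N$, and cut $(x,2x]$ into windows of length $L^2h^2$. We cannot tell which windows lie near level zero. Instead we show that in \emph{every} window, and at \emph{every} level, halving $h$ barely changes the local time. This statement involves only increments of $S$ inside the window, and only to a relative precision $L^{-O(1)}$, so it can be tested against the random model. It implies that $\ell(h)$ is essentially constant for $N^\ep\le h\le\sqrt x/L$. It remains to bound $\ell(\sqrt x/L)$ from below, and this is again a coarse statement.

There are as many as $N^{1-2\ep}$ windows, so the comparison with the model must preserve very small probabilities. The method of moments does not apply directly, since the high moments of $S$ grow too quickly. Section \ref{sec:transfer} gives a transference principle which needs only tail bounds, and Section \ref{sec:tails} proves these bounds. The estimate in a single window is proved in Section \ref{sec:local}, and the coarse lower bound in Section \ref{sec:coarse}. We combine them in Section \ref{sec:final}.

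\subsection{Sources of the methods}

Passing from characteristic functions to probabilities by band-limited functions is standard. It is used in \cite{KLM}, and in the study of bounded independence \cite{DKN}; see \cite{Di} for recent progress on the latter in Gaussian space. Section \ref{sec:tails} starts from the usual parametrization of square products. Moments in short intervals are studied in \cite{PWX} and \cite{MSSX}. Section \ref{sec:local} adapts Berman's method of local nondeterminism \cite{Be}.

In Section \ref{sec:coarse} we condition on the smaller primes, following Harper \cite{H1}, \cite{H2}. The splitting of the Euler product near $t=0$ also appears in \cite{GX}. The convexity argument in Lemma \ref{atoms} comes from the theory of spin glasses, whose methods were applied to random Euler products by Arguin and Tai \cite{AT}.

\subsection{Notation and conventions}

We fix $0<\ep<1/20$, let $N$ be a large power of two, and put $U=\log N$. We always assume $\omega(q)\le2\log U$. Implied constants and $o(1)$ terms may depend on $\ep$, but not on $q$ or $\pr^*$. We write $\|\cdot\|_k$ for the norm of $L^k(\pr)$ and $\|\cdot\|_*$ for that of $L^2(\pr^*)$. Distances in $\mathbb R^J$ are taken in the supremum norm. For an interval $I$ we put $S(I)=\sum_{n\in I}f(n)$.

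A \emph{block} is an interval $(x,2x]$, where $x$ is a power of two and $N^{1/3}\le x\le N/2$. A \emph{dyadic interval} is an interval $(jH,(j+1)H]$ contained in a block $(x,2x]$, where $j$ is an integer and $H\ge N^{\ep/2}$ is a power of two. Its \emph{index} is $T=x/H$. A \emph{window} is a dyadic interval of length $H\ge N^{2\ep}$.

\section{Mean values of real characters and other preliminaries}

\subsection{Deduction of Theorem \ref{main} from Theorem \ref{general}}

\begin{lem}\label{sieve}
Let $N\le z\le M^{1/5}$ and $N^k\le M^{1/10}$, and fix a sign $\pm$. For each $m\le M$ free of primes up to $z$, define $f_m\in\Omega$ by $f_m(p)=(\frac{\pm qm}p)$. For a suitable absolute $c_0>0$, the measure $c_0M^{-1}\log z\sum_m\delta_{f_m}$ is $k$-dominated.
\end{lem}

\begin{proof}
If $\deg Q\le k$, then $Q(f_m)=\sum_nc_n(\frac mn)$. Here $n\le Y=N^k$ is squarefree and $\sum|c_n|^2=\ex|Q|^2$. Majorize the condition on $m$ by Selberg's weight $w(m)=(\sum_{d\mid m,\,d\le z}\lambda_d)^2$, for which $|\lambda_d|\le1$ and $\sum_{m\le M}w(m)\ll M/\log z$.

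For $n\ne n'$, the function $m\mapsto(\frac m{nn'})$ is a non-principal character of modulus at most $8Y^2$. Hence $\sum_{m\le M}w(m)(\frac m{nn'})\ll z^2Y^2$, and
\[\sum_m|Q(f_m)|^2\ll\Big(\frac M{\log z}+z^2Y^3\Big)\sum_n|c_n|^2\ll\frac M{\log z}\,\ex|Q|^2.\qedhere\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Take $c=1/(C+2)$ and $k=U^C$, so that $N^k=X^{o(1)}$. By monotonicity we may assume that $N$ is a power of two. Write $D=\pm qm$, where $q$ is the part of $|D|$ composed of primes up to $N$.

By the Tur\'an--Kubilius inequality, only $O(X/\log U)$ discriminants have $\omega(q)>2\log U$. Since $\sum_{|D|\le X}\log q\ll XU$, only $o(X)$ have $q>\sqrt X$. For each remaining $q$ and each sign, apply Lemma \ref{sieve} with $M=X/q$ and $z=N$. By Theorem \ref{general}, the number of exceptional $m$ is $o(X/(qU))$. As $\sum_q1/q\le\prod_{p\le N}(1-1/p)^{-1}\ll U$, the total is $o(X)$.

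For an odd prime $p$ we have $(\frac\cdot p)=\chi_{\pm p}$. In this case we apply Lemma \ref{sieve} with $q=1$, $M=X$ and $z=X^{1/5}$.
\end{proof}

\subsection{Standard estimates}

Bonami's inequality \cite[Chapter 9]{OD} states that for real $c_s$, indexed by squarefree integers, and for $k\ge2$,
\begin{equation}\label{bonami}
\Big\|\sum_sc_sf(s)\Big\|_k^2\le\sum_s(k-1)^{\omega(s)}c_s^2.
\end{equation}
By Shiu's theorem \cite{Sh}, for fixed $\lambda\ge1$ and any dyadic interval $I$ we have
\begin{equation}\label{shiu}
\sum_{n\in I}\lambda^{\omega(n)}\ll|I|U^{\lambda}.
\end{equation}
By Huxley's theorem \cite{Hu}, the interval $(x,x+H]$ contains $\gg H/\log x$ primes when $x$ is large and $x^{3/5}\le H\le x$.

For $z\ge2$ we have $\Sigma(z,t):=\sum_{p\le z}\cos(t\log p)/p=\log|\zeta(1+1/\log z+it)|+O(1)$. The classical bounds for $\zeta$ and $1/\zeta$ therefore give
\begin{equation}\label{mertens}
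\Sigma(z,t)=\begin{cases}\log\min(\log z,1/|t|)+O(1),&|t|\le1,\\ O(\log\log(|t|+10)),&|t|\ge1.\end{cases}
\end{equation}

\begin{lem}\label{saw}
Let $B(t)=\{t\}-1/2$, and fix $\eta,A>0$. There is $\delta=\delta(\eta)\in(0,1/4)$ such that for $M^\eta\le F\le M^{1/\eta}$ and $\theta\in\{1/2,2\}$,
\[\sum_{M<m\le2M}B\big(F(M/m)^\theta\big)\ll M^{1-\delta},\qquad\sum_{M<p\le2M}B(FM/p)\ll\frac M{(\log M)^A}.\]
\end{lem}

\begin{proof}
By the inequalities of Koksma and Erd\H os--Tur\'an, it suffices to prove such bounds, for all $\eta$ and $A$, with $e^{2\pi it}$ in place of $B(t)$. The first bound is then van der Corput's derivative test \cite[Chapter 2]{GK}. For the second we use the equidistribution estimate of \cite[\S1.3]{MRSTT}. For $|Y|\le\exp((\log M)^{5/4})$ it gives
\[\sum_{M<p\le2M}e^{2\pi iY/p}=\int_M^{2M}e^{2\pi iY/t}\frac{dt}{\log t}+O_A\Big(\frac M{(\log M)^A}\Big).\]
When $Y=FM$, the integral is $O(M/F)$.
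\end{proof}

\section{A transference principle}\label{sec:transfer}

Let $R\ge U$ be an integer and put $\rho=e^{-1/R}$. Every function on $\Omega$ has an expansion $F=\sum_{A\subset\mathcal P}\widehat F(A)\prod_{p\in A}f(p)$. Let $\Pi_k$ be the projection onto the terms with $|A|\le k$. Let $\T$ be the noise operator, which multiplies $\widehat F(A)$ by $\rho^{|A|}$. Thus $\T F(f)$ is the mean of $F(f')$, where the $f'(p)$ are independent signs with means $\rho f(p)$.

\begin{pro}\label{transfer}
Let $\pr^*$ be $R^{12}$-dominated. Let $\mathbf P=(P_1,\dots,P_J)$, with $J\le R$, be a vector of real polynomials of degree at most $R$. Suppose that for every $j$,
\[\ex\big[\,|\T^{-1}P_j|^2\,\mathbf 1_{|\T^{-1}P_j|>R}\big]\le\delta.\]
Then for every $\G\subset\mathbb R^J$ we have
\[\pr^*\big(\dist(\mathbf P,\G)>4\big)\ll\pr(\mathbf P\notin\G)+R\delta+e^{-R}.\]
\end{pro}

We first show that the exponential of a smoothed bounded function is extremely close to a polynomial of low degree.

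\begin{lem}\label{decay}
Let $F$ be real with $|F|\le B$. If $M\ge e^2B$ is a positive integer and $k\ge8RM^2$, then $\|(1-\Pi_k)e^{i\T F}\|_2\le2e^{-M}$.
\end{lem}

\begin{proof}
Let $f^A$ be $f$ with the signs in $A$ reversed. Put $\partial_pG(f)=\frac12(G(f^{\{p\}})-G(f))$ and $\partial_A=\prod_{p\in A}\partial_p$, and define
\[[G]_\tau^2=\max_{f\in\Omega}\sum_A\tau^{|A|}|\partial_AG(f)|^2.\]
Replacing the maximum by the mean gives
\begin{equation}\label{spec}
\sum_A(1+\tau)^{|A|}|\widehat G(A)|^2\le[G]_\tau^2.
\end{equation}

Put $b=\T F$. With $f'$ as above, $\partial_Ab(f)$ is the mean of $F(f')\prod_{p\in A}e_p$, where
\[e_p=\frac{-\rho f(p)f'(p)}{1+\rho f(p)f'(p)}.\]
The $e_p$ are independent, with mean zero and variance $\rho^2/(1-\rho^2)\le R$. Bessel's inequality gives $[b]_{1/R}\le B$.

Next, the discrete Leibniz rule reads
\[\partial_A(b^m)(f)=\sum_{A_1\sqcup\dots\sqcup A_m=A}\ \prod_{i=1}^m\partial_{A_i}b\big(f^{A_1\cup\dots\cup A_{i-1}}\big).\]
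Apply the Cauchy--Schwarz inequality to these $m^{|A|}$ terms, and then sum over $A_m,A_{m-1},\dots,A_1$ in this order. We obtain $[b^m]_{1/(Rm)}\le B^m$. By \eqref{spec}, for $1\le m\le M$ we have
\[\|(1-\Pi_k)b^m\|_2\le B^me^{-k/(4Rm)}\le B^me^{-2M}.\]
Finally, $e^{ib}$ differs from $\sum_{m<M}(ib)^m/m!$ by at most $B^M/M!\le e^{-M}$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{transfer}]
Let $F_j$ equal $\T^{-1}P_j$ where this has modulus at most $R$, and zero elsewhere. Put $b_j=\T F_j$ and $Q_j=\Pi_{R^4}b_j$. Then
\[|b_j|\le R,\qquad\|P_j-Q_j\|_2^2\le\|P_j-b_j\|_2^2\le\delta,\qquad\|b_j-Q_j\|_2\le Re^{-R^3}.\]
There are at most $N^{R^4}$ monomials of degree at most $R^4$, so $|Q_j|\le Re^{R^5/2}$.

We begin with characteristic functions. Let $\xi\in[-20R,20R]^J$, and put $b=\xi\cdot\mathbf b$, $Q=\xi\cdot\mathbf Q$ and $\Pi=\Pi_{R^{12}-R^4}$. For $0\le s\le1$ let $G_s=\Pi e^{isb}$. Then
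\[\frac{dG_s}{ds}-iQG_s=i\Pi\big((b-Q)e^{isb}\big)+i(\Pi Q-Q\Pi)e^{isb}.\]
The operator $\Pi Q-Q\Pi$ has norm at most $2\max|Q|\le e^{R^5}$, and it annihilates polynomials of degree at most $R^{12}-2R^4$. By Lemma \ref{decay}, with $B=20R^3$ and $M=2R^5$, the right side has $L^2(\pr)$ norm at most $e^{-R^3/2}$.

The left side is a polynomial of degree at most $R^{12}$, so the same bound holds in $L^2(\pr^*)$. We multiply it by $e^{-isQ}$, which has modulus one, and integrate over $s$. Since $G_0=1$, this gives
\begin{equation}\label{char}
\big\|e^{i\xi\cdot\mathbf Q}-\Pi e^{i\xi\cdot\mathbf b}\big\|_*\le e^{-R^3/2}.
\end{equation}

Now let $\kappa$ be the probability density proportional to $(\sin(10v)/v)^{2R}$. Its Fourier transform is supported in $[-20R,20R]$, and its mass outside $[-1,1]$ is $O(e^{-4R})$. Let $\G'$ be the set of points of $[-R,R]^J$ within distance $1$ of $\G$. Let $\Psi$ be the convolution of $\kappa^{\otimes J}$ with the indicator function of the $1$-neighbourhood of $\G'$.

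Then $0\le\Psi\le1$. We have $\Psi=1+O(e^{-R})$ on $\G'$, and $\Psi=O(e^{-R})$ at distance more than $3$ from $\G$. Moreover $\Psi(v)=\int\widehat\Psi(\xi)e^{i\xi\cdot v}d\xi$, where $\widehat\Psi$ is supported in $[-20R,20R]^J$ and
\[\int|\widehat\Psi|\le(2R+2)^J(40R)^J\le e^{R^2}.\]
By \eqref{char} and a second use of domination,
\[\|1-\Psi(\mathbf Q)\|_*\le\|\Pi(1-\Psi(\mathbf b))\|_*+e^{-R}\le\|1-\Psi(\mathbf b)\|_2+e^{-R}.\]
If $\mathbf P\in\G$ and $\dist(\mathbf P,\mathbf b)\le1$, then $\mathbf b\in\G'$. It follows that
\[\pr^*(\dist(\mathbf Q,\G)>3)\ll\pr(\mathbf P\notin\G)+J\delta+e^{-R}.\]
Domination also gives $\pr^*(\dist(\mathbf P,\mathbf Q)>1)\le J\delta$, which completes the proof.
\end{proof}

\section{Tail bounds in short intervals}\label{sec:tails}

\begin{pro}\label{tails}
There is an absolute constant $C_1\ge40$ with the following property. Let $I$ be a dyadic interval of length $H$ and index $T$, and let $P=\sum_{n\in I}a_nf(n)$ with $a_n\in[-1,1]$. Then for all $\lambda\ge U^{C_1}$,
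\[\pr\big(|P|>\lambda\sqrt H\big)\ll T^{-2}\lambda^{-5}.\]
\end{pro}

It is essential that $C_1$ does not depend on $\ep$. Write $n=s(n)b^2$ with $s(n)$ squarefree. The main step is the following count.

\begin{lem}\label{count}
Let $1\le G\le H$. Let $\mathcal N$ be a set of integers $n\in I$ with $s(n)\ge HG$ and $\omega(s(n))\le r$. The number of $j$-tuples of distinct elements of $\mathcal N$ whose product is a square is at most $(4j^{2r}HG^{-1/6})^{j/2}$.
\end{lem}

\begin{proof}
For such a tuple, each prime divides an even number of the $s(n_i)$. Pairing its occurrences, we may write
\[s(n_i)=\prod_{l\ne i}a_{il},\qquad a_{il}=a_{li}.\]
Since $a_{il}$ divides $n_i-n_l$, we have $a_{il}\le H$. We shall bound the number of \emph{configurations}, by which we mean tuples together with such an array.

Put $\beta_i=\prod_{l<i}a_{il}$ and $\gamma_i=\prod_{l>i}a_{il}$, and build a configuration one row at a time. At stage $i$ the number $\beta_i$ is known. There are at most $H/\beta_i+1$ choices for $n_i$, and then at most $j^r$ ways to factor $\gamma_i$. Hence
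\begin{equation}\label{weight}
\sum_{\text{configurations}}\ \prod_{i=1}^j(H/\beta_i+1)^{-1}\le j^{rj}.
\end{equation}

By symmetry, \eqref{weight} holds for every ordering of the indices. We average over orderings, and denote this average by $\mathbb A$. Reversing the order interchanges $\beta_i$ and $\gamma_i$. Since $\beta_i\gamma_i\ge HG$ and $G\le H$, we have
\[2\mathbb A\log(H/\beta_i+1)=\mathbb A\log\big((H/\beta_i+1)(H/\gamma_i+1)\big)\le\log4H-\mathbb A\log\min(G,\beta_i,\gamma_i).\]
We claim that the last average is at least $g/6$, where $g=\log G$. By Jensen's inequality, each configuration then has average weight at least $(4HG^{-1/6})^{-j/2}$ in \eqref{weight}, and the lemma follows.

To prove the claim, we may assume $g>0$. The numbers $\log a_{il}$ have sum at least $2g$, and their sum is still at least $g$ when any one of them is removed. We may therefore choose $0\le w_l\le\min(g,\log a_{il})$ with $\sum_lw_l=2g$. Let $w$ and $w'$ be the sums of the $w_l$ over the indices before and after $i$. Then
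\[2g\,\mathbb A\min(w,w')\ge\mathbb A(ww')=\frac16\sum_lw_l(2g-w_l)\ge\frac{g^2}3.\]
As $\min(w,w')\le\log\min(G,\beta_i,\gamma_i)$, the claim follows.
\end{proof}

\begin{proof}[Proof of Proposition \ref{tails}]
Let $I=(x',x'+H]\subset(x,2x]$. We first choose $G$ and $0<\kappa\le1/4$ such that
\begin{equation}\label{irreg}
T^\kappa\le G\le H,\qquad\#\{n\in I:s(n)<HG\}\ll HT^{-\kappa}.
\end{equation}

\emph{Case 1: $H\ge x^{2/3}$.} Take $G=T^{1/2}$ and $\kappa=1/4$. The integers in question have $b>T^{1/4}$, so their number is $\ll HT^{-1/4}+\sqrt x\ll HT^{-1/4}$.

\emph{Case 2: $H<x^{2/3}$.} For $\sqrt H\le M\le x^{3/4}$, Lemma \ref{saw} bounds the number of $n\in I$ with $M<s(n)\le2M$ by
\[\sum_{M<m\le2M}\Big(\big\lfloor\sqrt{(x'+H)/m}\big\rfloor-\big\lfloor\sqrt{x'/m}\big\rfloor\Big)\ll H\sqrt{M/x}+M^{1-\delta},\]
where $\delta=\delta(\ep)$. Take $G=H^{\delta/2}$, so that $HG\le x^{3/4}$. Treating $s(n)\le\sqrt H$ trivially, we find that the count in \eqref{irreg} is $\ll Hx^{-1/8}+H^{1-\delta/2}$. Thus \eqref{irreg} holds with some $\kappa=\kappa(\ep)$. Note that $T\ge N^{1/9}$ in this case.

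Let $\theta\in(0,\kappa)$ be sufficiently small in terms of $\kappa$. For $1\le r\le\theta\log T$, let $\mathcal N_r$ be the set of $n\in I$ with $s(n)\ge HG$ and $\omega(s(n))=r$. Let $\mathcal N_0$ be the rest of $I$, and write $P=\sum_{r\ge0}P_r$ accordingly.

Suppose that $r\ge1$, and let $k$ be the least even integer with $k\ge5(\log T)/r$. By the choice of $\theta$, we have $(ek)^r\le T^{\kappa/12}\le G^{1/12}$. From any $k$-tuple with square product we can remove equal pairs until the remaining entries are distinct. Lemma \ref{count} therefore gives
\[\ex P_r^k\le\sum_{j\text{ even}}\binom kj(k|\mathcal N_r|)^{(k-j)/2}(4k^{2r}HG^{-1/6})^{j/2}\le\Big(\sqrt{k|\mathcal N_r|}+2e^{-r}\sqrt H\Big)^k.\]
By \eqref{shiu} we have $|\mathcal N_r|\ll8^{-r}HU^8$. Hence $\|P_r\|_k\le e^{-r}U^5\sqrt H$, and so $\pr(|P_r|>U^5\sqrt H)\le T^{-5}$. Summing over $r$, we obtain
\[\pr\big(|P-P_0|>U^6\sqrt H\big)\le T^{-4}.\]

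We turn to $P_0$. By \eqref{irreg} and \eqref{shiu}, $|\mathcal N_0|\ll HT^{-\theta}U^3$. The number $\nu(s)$ of $n\in I$ with $s(n)=s$ is at most $1+H/(2\sqrt{sx})$, so $\nu(s)^2\le\nu(s)+H/(sT)$. Put $k=\lceil20/\theta\rceil$. By \eqref{bonami}, the Cauchy--Schwarz inequality and \eqref{shiu},
\[\|P_0\|_k^2\ll\sum_{n\in\mathcal N_0}k^{\omega(n)}+\frac HTU^k\ll HT^{-\theta/2}U^{k^2}.\]
Consequently $\pr(|P_0|>U^{A}\sqrt H)\ll T^{-5}U^{k(k^2-A)}$ for any $A>0$. In Case 1 the integer $k$ is absolute, and in Case 2 a factor $T^{-1}$ absorbs any fixed power of $U$. So for a suitable absolute $C_1\ge40$ we have $\pr(|P|>U^{C_1}\sqrt H)\ll T^{-4}$.

The same use of \eqref{bonami} gives $\|P\|_{12}^2\ll HU^{11}$, and hence $\pr(|P|>\lambda\sqrt H)\ll U^{66}\lambda^{-12}$. The proposition follows on taking the geometric mean of these two bounds.
\end{proof}

From now on, $K$ is the least power of two with $K\ge U^{C_1}$, and
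\[L=K^8,\qquad R=L^{10}.\]
We take the constant $C$ in Theorem \ref{general} so large that $U^C\ge R^{12}$.

\section{Local time in a single window}\label{sec:local}

Our bump function is
\begin{equation}\label{phi}
\phi(v)=\frac{v-\sin v}{v^3}=\frac14\int_{-1}^1(1-|\xi|)^2e^{i\xi v}d\xi\asymp\frac1{1+v^2}.
\end{equation}
We use the three test functions
\[\psi_0(v)=2\phi(2v)-\phi(v),\qquad\psi_\pm(v)=\phi(v)-C_2\phi(C_2(v\pm1)).\]
The absolute constant $C_2$ is taken so large that $\psi_\pm(v)\ge\phi(v)/2$ whenever $\pm v\ge0$. The letter $\psi$ denotes any one of these three functions. Each is Lipschitz and $O(\phi)$. Moreover $\psi(v)=\int\widehat\psi(\xi)e^{i\xi v}d\xi$, where $\widehat\psi$ is Lipschitz, has compact support and vanishes at $0$. In particular $\widehat\psi(\xi)\ll|\xi|^{1/4}$.

\begin{pro}\label{local}
Let $W=(n_0,n_0+H]$ be a window. With $\pr$-probability $1-O(N^{-8})$ we have
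\[\Big|\sum_{n\in W}\psi\Big(\frac{S(n)-S(n_0)-a}h\Big)\Big|\le U^4h^{5/4}H^{3/8}\]
for each $\psi$, all integers $|a|\le2N$, and all powers of two $h\in[\sqrt H/L,\sqrt H]$.
\end{pro}

Call $n\in W$ \emph{free} if $(n,q)=1$ and some prime $p>H$ divides $n$ exactly once. Such a prime divides no other element of $W$.

\begin{lem}\label{free}
Every interval $(x',x'+H']\subset W$ with $H'\ge H/(LU)^2$ contains at least $H'/U^2$ free integers.
\end{lem}

\begin{proof}
Let $W\subset(x,2x]$. If $H\ge x^{2/3}$, the primes not dividing $q$ suffice, by Huxley's theorem.

Suppose that $H<x^{2/3}$. Let $q_0$ be the product of the prime factors of $q$ up to $U^3$. Then $q_0=N^{o(1)}$, and $q_0$ has at most $U^2$ divisors. By Lemma \ref{saw}, the number of pairs $(p,m)$ with $H<p\le2H$, $(m,q_0)=1$ and $n=pm\in(x',x'+H']$ is
\[\sum_{d\mid q_0}\mu(d)\sum_{H<p\le2H}\Big(\Big\lfloor\frac{x'+H'}{dp}\Big\rfloor-\Big\lfloor\frac{x'}{dp}\Big\rfloor\Big)=\frac{\varphi(q_0)}{q_0}\sum_{H<p\le2H}\frac{H'}p+O\Big(\frac{H'}{U^3}\Big).\]
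This is $\gg H'/(U\log U)$, and each $n$ arises from $O(1)$ pairs. Only $O(H'U^{-3}\log U)$ of these integers $n$ are divisible by one of the remaining prime factors of $q$.

It remains to discard the pairs with $p^2\mid n$. If $H\le x^{2/5}$, there are $O(H^{1-\delta})$ of them, by Lemma \ref{saw} with $\theta=2$. If $H>x^{2/5}$, the integer $n/p^2\le2\sqrt H$ determines the pair. In both cases their number is negligible.
\end{proof}

\begin{proof}[Proof of Proposition \ref{local}]
For each free $n$ choose one prime as in the definition, and condition on the values of $f$ at all other primes. The values $f(n)$ at the free $n\in W$ are now independent uniform signs, and the other values on $W$ are fixed. In this proof $\ex$ denotes the conditional expectation.

Fix $\psi$, $a$ and $h$, and let $Y$ be the sum in the proposition. Let $k$ be the least even integer with $k\ge U$. We expand $Y^k$, order the variables as $n_1\le\dots\le n_k$, and insert $\psi(v/h)=h\int\widehat\psi(h\xi)e^{i\xi v}d\xi$. Put $t_i=n_i-n_{i-1}$ and $\zeta_i=\xi_i+\dots+\xi_k$, with $\zeta_{k+1}=0$. If $(n_{i-1},n_i]$ contains $m_i$ free integers, then
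\[\ex Y^k\le k!\sum_{n_1\le\dots\le n_k}\int_{\mathbb R^k}\prod_{i=1}^kh|\widehat\psi(h\xi_i)|\,|\cos\zeta_i|^{m_i}\,d\xi.\]

On the support of the integrand we have $\zeta_i\ll U/h$. Lemma \ref{free} gives $m_i\ge(t_i-h^2/U^2)/U^2$, so
\[|\cos\zeta_i|^{m_i}\ll\exp\big(-(t_i+1)\zeta_i^2/(2U^2)\big).\]
We also have $h|\widehat\psi(h\xi_i)|\ll h^{5/4}(|\zeta_i|^{1/4}+|\zeta_{i+1}|^{1/4})$. The product of these brackets is a sum of at most $2^k$ terms $\prod|\zeta_i|^{e_i/4}$, where $e_i\in\{0,1,2\}$ and $\sum e_i=k$. We take the $\zeta_i$ as variables of integration, and note that
\[\sum_{t=0}^H\int_{\mathbb R}|\zeta|^{e_i/4}\exp\Big(-\frac{(t+1)\zeta^2}{2U^2}\Big)d\zeta\ll U^2H^{1/2-e_i/8}.\]
It follows that $(\ex Y^k)^{1/k}\ll U^3h^{5/4}H^{3/8}$. By Markov's inequality the stated bound fails with probability at most $N^{-10}$. We conclude by summing over $\psi$, $a$ and $h$.
\end{proof}

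\section{Local time at a coarse resolution}\label{sec:coarse}

Put $g(u)=e^{-u/2}S(e^u)$ and $\I=[(1-\ep)U,U]$. All probabilities in this section refer to $\pr$.

\begin{pro}\label{coarse}
With probability $1-o(1)$ we have $\int_\I L\phi(Lg(u))\,du\ge1$.
\end{pro}

Let $y=N^{2/3}$. For $z\le y$, define $g_z$ in the same way as $g$, but with the sum restricted to $z$-smooth integers. Thus $g_z=g$ on $(-\infty,\log z]$. Put $F_z(s)=\prod_{p\le z}(1-f(p)p^{-s})^{-1}$. For $\sigma\ge0$, Plancherel's theorem gives
\[Z_z(\sigma):=\int_0^\infty g_z(u)^2e^{-2\sigma u}du=\frac1{2\pi}\int_{\mathbb R}\frac{|F_z(\frac12+\sigma+it)|^2}{|\frac12+\sigma+it|^2}dt.\]
We write $Z=Z_y(0)$, and introduce the probability measures
\[d\nu=\frac{dt}{2\pi(1/4+t^2)},\qquad d\mu=Z^{-1}|F_y(\tfrac12+it)|^2d\nu.\]
Conditionally on the primes up to $y$, the function $g$ is close to a Gaussian process on $\I$ whose covariance is governed by $\mu$. We first collect the facts about this covariance that we need.

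\subsection{The random Euler product}

Put $c_p(t)=\cos(t\log p)$, and let $\sum'$ denote a sum over primes not dividing $q$. The omitted primes are harmless, since $\sum_{p\mid q}p^{-1/2}\ll\sqrt{\log U}$. We have
\begin{equation}\label{logF}
\log|F_z(\tfrac12+it)|=\sideset{}{'}\sum_{p\le z}\Big(\frac{f(p)c_p(t)}{\sqrt p}+\frac{c_p(2t)}{2p}\Big)+O(1).
\end{equation}
Hence for $0\le\beta\le1$ and $1\le z\le y$,
\begin{equation}\label{momF}
\ex\Big|\frac{F_y}{F_z}(\tfrac12+it)\Big|^{2\beta}\asymp\exp\Big(\sideset{}{'}\sum_{z<p\le y}\frac{\beta^2+(\beta^2+\beta)c_p(2t)}p\Big).
\end{equation}
Fix $0<\eta\le1/30$. Let $\Gamma=\{t:U^{-\eta}\le|t|\le U^\eta\}$ and $Y_z(\beta)=\int_\Gamma|F_z(\frac12+it)|^{2\beta}d\nu$. By \eqref{momF} and \eqref{mertens},
\begin{equation}\label{annealed}
\ex Y_y(\beta)\le U^{\beta^2+2\eta+o(1)}.
\end{equation}

\begin{lem}\label{size}
We have $\ex\log Y_y(1)\ge(1-o(1))\log U$. With probability $1-o(1)$, we have $Z=(1+o(1))Y_y(1)$ and $U^{1/2}\le Z\le U^{11/10}$.
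\end{lem}

\begin{proof}
Supply further independent signs at the primes outside $\mathcal P$, and let $\tilde f$ be the resulting Rademacher multiplicative function, supported on squarefree integers. Define $\tilde F$, $\tilde Z$ and $\tilde Y$ from $\tilde f$ in the way that $F_y$, $Z$ and $Y_y(1)$ are defined from $f$. Harper \cite[Theorem 2]{H1} proved that
\[\ex\Big|\sum_{n\le x}\tilde f(n)\Big|\asymp\frac{\sqrt x}{(\log\log x)^{1/4}}.\]
The Cauchy--Schwarz inequality on $[0,\log y]$ therefore gives $\ex\tilde Z^{1/2}\gg U^{1/2}(\log U)^{-1/4}$. Since $\ex|\tilde F(\frac12+it)|^2\ll U$, we have $\ex\tilde Y\ll U$ and $\ex(\tilde Z-\tilde Y)\ll U^{1-\eta}$. The Paley--Zygmund inequality, applied to $\tilde Y^{1/2}$, now shows that $\tilde Y\ge U^{1-o(1)}$ with probability $\gg(\log U)^{-1/2}$.

By \eqref{mertens} we have $|F_y|\ge U^{-o(1)}|\tilde F|$ on $\frac12+i\Gamma$, so the same holds for $Y_y(1)$. Reversing $f(p)$ changes $\log Y_y(1)$ by $O(p^{-1/2})$. The bounded differences inequality \cite{Mc} then gives, for some $c'>0$,
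\[\pr\big(|\log Y_y(1)-\ex\log Y_y(1)|>(\log U)^{2/3}\big)\le2\exp(-c'(\log U)^{1/3}).\]
This proves the first assertion. It also shows that $Y_y(1)\ge U^{1-o(1)}$ with probability $1-o(1)$.

In view of \eqref{annealed}, it remains to show that $Z-Y_y(1)\le U^{1-\eta+o(1)}$ with probability $1-o(1)$. For the range $|t|>U^\eta$ this follows from \eqref{momF}, \eqref{mertens} and Markov's inequality.

Cover the range $|t|<U^{-\eta}$ by the set $|t|\le\tau=2/U$ and by $O(\log U)$ sets $\tau/2<|t|\le\tau$ with $4/U\le\tau\le2U^{-\eta}$. On each set put $z=e^{1/\tau}$. For $p\le z$, both $1-c_p(t)$ and $1-c_p(2t)$ are $O(\tau\log p)$. So \eqref{logF}, \eqref{momF} and \eqref{mertens} give
\[\ex\big|F_y(\tfrac12+it)/F_z(\tfrac12)\big|^2\le\tau U^{1+o(1)}.\]
By \eqref{logF} and Kolmogorov's inequality, with probability $1-o(1)$ we have $F_z(\frac12)^2\le\tau^{-1}U^{o(1)}$ for all these $\tau$. By Markov's inequality, with probability $1-o(1)$ each set contributes at most $\tau U^{1+o(1)}$ to $Z$. This suffices.
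\end{proof}

\begin{lem}\label{atoms}
The quantity $(\mu\times\mu)\{|t-t'|\le U^{-1/2}\}$ tends to zero in probability.
\end{lem}

\begin{proof}
The function $\Lambda(\beta)=\ex\log Y_y(\beta)$ is convex. By Lemma \ref{size}, Jensen's inequality and \eqref{annealed},
\begin{equation}\label{convex}
\Lambda'(1)\ge\frac{\Lambda(1)-\Lambda(1-\sqrt\eta)}{\sqrt\eta}\ge(2-3\sqrt\eta-o(1))\log U.
\end{equation}
Let $\mu_\Gamma$ be $\mu$ conditioned on $\Gamma$, and let $\langle\cdot\rangle$ denote its mean. Reversing $f(p)$ multiplies $|F_y|^2$ by a factor $1-4f(p)c_p(t)/\sqrt p+O(1/p)$, which is bounded above and below. Pairing $f$ with $f^{\{p\}}$ gives
\begin{equation}\label{flip}
\ex\big[f(p)\langle c_p\rangle\big]=\frac2{\sqrt p}\,\ex\big[\langle c_p^2\rangle-\langle c_p\rangle^2\big]+O(1/p).
\end{equation}
Now $\Lambda'(1)=2\ex\langle\log|F_y|\rangle$. By \eqref{logF}, \eqref{flip} and \eqref{mertens},
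\begin{align*}
\Lambda'(1)&=\sideset{}{'}\sum_{p\le y}\frac{\ex[2+3\langle c_p(2t)\rangle-4\langle c_p\rangle^2]}p+O(1)\\
&\le(2+3\eta+o(1))\log U-4\,\ex\sum_{p\le y}\frac{\langle c_p\rangle^2}p.
\end{align*}
As $\mu_\Gamma$ is even, the last sum equals $\iint\Sigma(y,t-t')\,d\mu_\Gamma\,d\mu_\Gamma$. By \eqref{mertens} the integrand is always at least $-o(\log U)$, and it is at least $\frac12\log U-O(1)$ when $|t-t'|\le U^{-1/2}$. Comparing with \eqref{convex}, we obtain
\[\ex\,(\mu_\Gamma\times\mu_\Gamma)\{|t-t'|\le U^{-1/2}\}\le3\sqrt\eta+o(1).\]
By Lemma \ref{size}, $\mu(\Gamma)\to1$ in probability. Since $\eta$ can be taken arbitrarily small, the lemma follows.
\end{proof}

\begin{lem}\label{growth}
Let $E(r)=\int_0^rg(u)^2du$, and fix $\delta>0$. For large $N$, with probability at least $1-\delta$ we have
\[E(r)\gg_\delta(r/U)^{3/2}Z\qquad\text{for all }0<r\le U/4.\]
\end{lem}

\begin{proof}
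Take $\eta=1/30$. Let $U^{1/6}\le r\le U/4$, $z=e^r$ and $2\le A\le r$. By the prime number theorem, $\sum_{z<p\le y}c_p(2t)/p=O(1)$ for $t\in\Gamma$. Conditioning on the primes up to $z$ and using \eqref{momF}, we find that with probability $1-O(e^{-A})$,
\begin{equation}\label{g1}
Y_y(1)\le e^A(U/r)Y_z(1)\le e^A(U/r)Z_z(0).
\end{equation}

Next let $0\le\sigma\le1$, and let $\langle\cdot\rangle$ be the mean for the density proportional to $|F_z(s)/s|^2$ on the line $\Re s=\frac12+\sigma$. The argument for \eqref{flip} gives $\ex[f(p)\langle c_p\rangle]\ll p^{-1/2-\sigma}$. Hence
\[-\frac d{d\sigma}\ex\log Z_z(\sigma)=2\,\ex\Big\langle\Re\Big(\frac1s-\frac{F_z'}{F_z}(s)\Big)\Big\rangle\ll1+\sum_{p\le z}\frac{\log p}{p^{1+2\sigma}}\ll\min(r,1/\sigma).\]
So the nonnegative variable $\log(Z_z(0)/Z_z(A/r))$ has mean $O(\log A)$. With probability $1-O(A^{-1}\log A)$ it is at most $A$, and then
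\begin{equation}\label{g2}
E(r)\ge Z_z(A/r)-e^{-2A}Z_z(0)\ge\tfrac12e^{-A}Z_z(0).
\end{equation}

Let $\lambda_0$ be large in terms of $\delta$, and put $\lambda_i=(1.1)^i\lambda_0$. Apply \eqref{g1} and \eqref{g2} with $r_i=Ue^{-\lambda_i}$ and $A=\lambda_i/10$, stopping after the first $i$ for which $r_i\le U^{1/4}$. All these $r_i$ exceed $U^{1/6}$, and the failure probabilities sum to at most $\delta/2$. On the event of Lemma \ref{size} we obtain $E(r_i)\gg(r_i/U)^{6/5}Z$. By monotonicity, this proves the lemma for $r\ge U^{1/4}$.

For smaller $r$, we have $E(r)\gg\min(r,1)$, because $g(u)=e^{-u/2}$ on $[0,\log2)$. This suffices, since $Z\le U^{11/10}$.
\end{proof}

\subsection{Proof of Proposition \ref{coarse}}

Condition on $f(p)$ for $p\le y$. For $u\in\I$ we have
\[g(u)=g_y(u)+\sideset{}{'}\sum_{y<p\le N}\frac{f(p)}{\sqrt p}\,g_y(u-\log p).\]
Each coefficient here has modulus at most $e^{u/2}/p\le N^{-1/6}$. We compare $g$ with the Gaussian process
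\[\X(u)=g_y(u)+\int_{\log y}^Ug_y(u-w)\frac{d\mathbb B(w)}{\sqrt w},\]
where $\mathbb B$ is an independent Brownian motion. Let $\mathcal O$ and $\mathcal O_\X$ be the averages over $\I$ of $L\phi(Lg(u))$ and $L\phi(L\X(u))$.

The conditional covariance of $g(u)$ and $g(u')$ is
\[e^{-(u+u')/2}\sum_{m,m'\le N^{1/3}}f(mm')\,\#\{p\nmid q:y<p\le\min(e^u/m,e^{u'}/m')\}.\]
Replacing the count of primes by the logarithmic integral gives the covariance $\mathcal C(u,u')$ of $\X$. By the prime number theorem, the difference between the two has $L^2(\pr)$ norm
\[\ll e^{-c'\sqrt U}\Big(\sum_{n\le N}\frac{\tau_4(n^2)}n\Big)^{1/2}\ll U^5e^{-c'\sqrt U}\]
for some $c'>0$, where $\tau_4$ is the fourfold divisor function. Also, if $\max|\theta_p|\le1$, then $\prod\cos\theta_p=\exp(-\frac12\sum\theta_p^2)+O(\max\theta_p^2)$.

By \eqref{phi}, the first two conditional moments of $\mathcal O$ are integrals of characteristic functions at frequencies at most $L=U^{O(1)}$. So with probability $1-o(1)$ they agree with those of $\mathcal O_\X$ up to $O(U^{-10})$. We assume this, together with the conclusions of Lemmas \ref{size}, \ref{atoms} and \ref{growth}. Implied constants may now depend on $\delta$.

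Put $v=Z/U$, so that $U^{-1/2}\le v\le U^{1/10}$. We have $E(U/4)/U\le\mathcal C(u,u)\le Z/\log y$, and hence $\mathcal C(u,u)\asymp v$. Since $\int g_y^2=Z$, we have $g_y(u)^2\ll v$ on at least half of $\I$. For such $u$, the density of $\X(u)$ is $\gg v^{-1/2}$ on $[-1/L,1/L]$. Thus $\mathcal O_\X$ has conditional mean $\asymp v^{-1/2}$.

We now bound its variance. Let $\varrho=\varrho(u,u')$ be the correlation of $\X(u)$ and $\X(u')$. If $u'<u$, the part of $\X(u)$ coming from $w\in(u',u]$ is independent of the rest of $\X(u)$ and of $\X(u')$. Its variance is at least $E(u-u')/U$. By Lemma \ref{growth},
\[1-\varrho^2\gg(|u-u'|/U)^{3/2}.\]
The standard bivariate normal density with correlation $\varrho$ differs from the product density by $O(|\varrho|/\sqrt{1-\varrho^2})$, uniformly. By H\"older's inequality with exponents $5$ and $5/4$, the conditional variance of $\mathcal O_\X$ is therefore
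\[\ll\frac1{vU^2}\iint_{\I^2}|\varrho|\Big(\frac{|u-u'|}U\Big)^{-3/4}du\,du'\ll\frac1v\Big(\frac1{U^2}\iint_{\I^2}\varrho^2\,du\,du'\Big)^{1/5}.\]

To bound the last integral, write $\mathcal C(u,u')=\int_{\log y}^Ug_y(u-w)g_y(u'-w)\,dw/w$. We square this and extend the integration in $u,u'$ to $\mathbb R^2$. Since $\int g_y(u)g_y(u+w)\,du=Z\int e^{itw}d\mu(t)$, we obtain
\begin{align*}
\frac1{U^2}\iint_{\I^2}\varrho^2\,du\,du'&\ll\frac1{U^2}\iint_{[0,U]^2}\Big|\int e^{it(w-w')}d\mu(t)\Big|^2dw\,dw'\\
&=\iint\Big|\frac1U\int_0^Ue^{i(t-t')w}dw\Big|^2d\mu(t)\,d\mu(t').
\end{align*}
This is $o(1)$ by Lemma \ref{atoms}. Chebyshev's inequality now gives $\mathcal O\gg v^{-1/2}\ge U^{-1/20}$ with conditional probability $1-o(1)$. Since $|\I|=\ep U$ and $\delta$ is arbitrary, the proposition follows.\qed

\section{Counting sign changes: Proof of Theorem \ref{general}}\label{sec:final}

\subsection{Passing to a dominated measure}

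\begin{pro}\label{good}
Let $\pr^*$ be $R^{12}$-dominated. The following statements hold outside a set of $\pr^*$-measure $o(1)$.
\begin{itemize}
\item[(A)] Every dyadic interval $I$ satisfies $|S(I)|\le2K\sqrt{|I|}$.
\item[(B)] For every window $W$ of length $H$, each $\psi$, all integers $|a|\le N$, and all powers of two $h\in[\sqrt H/L,\sqrt H]$,
\[\sum_{n\in W}\psi\Big(\frac{S(n)-a}h\Big)\ll U^4h^{5/4}H^{3/8}.\]
\item[(C)] We have $\int_\I L\phi(Lg(u))\,du\ge1/2$.
\end{itemize}
\end{pro}

\begin{proof}
Let $\mathbf P$ be a vector of at most $R$ polynomials of the form $L^3S(I')/\sqrt{|I|}$. Here $I'$ is a subinterval of a dyadic interval $I$ of index at least $T$, and both may vary with the coordinate. The operator $\T^{-1}$ multiplies each $f(n)$ by a number in $[1,2]$. On integrating Proposition \ref{tails}, we see that Proposition \ref{transfer} applies with $\delta\ll L^6T^{-2}(R/L^3)^{-3}$. Thus for every $\G$,
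\begin{equation}\label{use}
\pr^*(\dist(\mathbf P,\G)>4)\ll\pr(\mathbf P\notin\G)+T^{-2}L^{-5}.
\end{equation}
Each block contains $T$ dyadic intervals of index $T$. So the sum of $T^{-2}K^{-5}$ over all dyadic intervals is $O(UK^{-5})=o(1)$.

For (A), apply \eqref{use} to the single polynomial $L^3S(I)/\sqrt{|I|}$, with $\G=[-KL^3,KL^3]$. Then use Proposition \ref{tails} and sum over $I$.

Suppose that (A) holds for the dyadic subintervals of a window $W$. Splitting an arbitrary interval $I'\subset W$ into dyadic pieces gives
\begin{equation}\label{holder}
S(I')\ll K\sqrt{|I'|}+N^{\ep/2}.
\end{equation}

For (B), let $W=(n_0,n_0+H]$ have index $T$. Let $\mathbf P_W$ be the vector with coordinates
\[L^3H^{-1/2}\big(S(n_0+jH/L^8)-S(n_0)\big),\qquad1\le j\le L^8.\]
Suppose that $f$ and $f'$ both satisfy (A) inside $W$, and that $\dist(\mathbf P_W(f),\mathbf P_W(f'))\le4$. By \eqref{holder}, for all $n\in W$ we have
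\begin{equation}\label{close}
S_f(n)-S_f(n_0)=S_{f'}(n)-S_{f'}(n_0)+O(\sqrt H/L^3).
\end{equation}
Let $\G$ be the set of values $\mathbf P_W(f')$, where $f'$ satisfies (A) inside $W$ and the conclusion of Proposition \ref{local}. Propositions \ref{tails} and \ref{local} give $\pr(\mathbf P_W\notin\G)\ll T^{-2}K^{-5}$.

By \eqref{use}, outside a set of $\pr^*$-measure $O(T^{-2}K^{-5})$, every $f$ satisfying (A) obeys \eqref{close} for some such $f'$. As $\psi$ is Lipschitz, the sums in Proposition \ref{local} for $f$ and $f'$ then differ by $O(H/L^2)$. This is $O(h^{5/4}H^{3/8})$. Replacing $a$ by $a-S_f(n_0)$ and summing over $W$ proves (B).

For (C), let $\mathbf P$ be the concatenation of the vectors $\mathbf P_W$ over all blocks $W$. It has at most $UL^8\le R$ coordinates. Let $\G$ be the set of values $\mathbf P(f')$, where $f'$ satisfies (A) and the conclusion of Proposition \ref{coarse}. We apply \eqref{use} with $T=1$, and add up \eqref{close} over the blocks.

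Outside a set of $\pr^*$-measure $o(1)$, we obtain such an $f'$ with $S_f(n)-S_{f'}(n)\ll\sqrt n/L^3+N^{1/3}$ for all $n\le N$. The integrals in (C) for $f$ and $f'$ then differ by $O(U/L)$.
\end{proof}

\subsection{Descending through the scales}

The rest of the argument is deterministic. Let $f$ satisfy (A), (B) and (C). Fix a block $(x,2x]$ and an integer $|a|\le N$. For powers of two $h$, put
\[\ell(h)=\frac1{h\sqrt x}\sum_{x<n\le2x}\phi\Big(\frac{S(n)-a}h\Big).\]
Replacing $\phi$ by $\psi_0$ in this sum gives $\ell(h/2)-\ell(h)$. Let $h_0$ be the least power of two with $h_0\ge N^\ep$, and let $h_1$ be the largest with $h_1\le\sqrt x/L$.

Trivially $\ell(h)\ll1$ for $h\ge\sqrt x/2$. For $\sqrt x/L\le h\le\sqrt x$, applying (B) to the whole block gives $\ell(h/2)-\ell(h)\ll U^4(h/\sqrt x)^{1/4}$. Hence
\begin{equation}\label{top}
\ell(h)\ll U^4\qquad(h\ge h_1).
\end{equation}

Now let $h_0\le h\le h_1$, and cut the block into windows $W$ of length $H=L^2h^2$. We claim that each of them satisfies
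\[\sum_{n\in W}\psi\Big(\frac{S(n)-a}h\Big)\ll U^4L^{-5/4}\sum_{n\in W}\phi\Big(\frac{S(n)-a}{KLh}\Big).\]
Suppose first that $|S(n)-a|\le KLh$ for some $n\in W$. By \eqref{holder}, the sum on the right is $\gg H$. By (B), the left side is $\ll U^4L^{-5/4}H$. In the opposite case the claim holds term by term, since $\psi(v/h)\ll(KL)^{-2}\phi(v/(KLh))$ for $|v|>KLh$.

Summing the claim over the windows and recalling that $L=K^8$, we obtain
\begin{equation}\label{key}
\frac1{h\sqrt x}\sum_W\Big|\sum_{n\in W}\psi\Big(\frac{S(n)-a}h\Big)\Big|\ll\frac{U^4}K\,\ell(KLh).
\end{equation}
In particular $\ell(h/2)-\ell(h)\ll U^4K^{-1}\ell(KLh)$. There are $O(U)$ scales, and $K\ge U^{40}$. Downward induction from \eqref{top} therefore gives
\begin{equation}\label{stable}
\ell(h)\ll U^4\quad(h\ge h_0),\qquad\ell(h_0)=\ell(h_1)+O(U^9/K).
\end{equation}

\subsection{The upper bound}

By \eqref{stable}, the block contains $\ll h_0\sqrt x\,U^4$ solutions of $S(n)=a$. The blocks cover all but $O(N^{1/3})$ of the integers up to $N$. Hence
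\[M_f(N)\ll N^{1/2+\ep}U^4.\]

\subsection{The lower bound}

Take $a=0$. The contribution of a block to the integral in (C) is $O(\ell(h_1))$. So some block with $x\gg N^{1-\ep}$ has $\ell(h_1)\gg1/U$. By \eqref{stable}, it also has $\ell(h_0)\gg1/U$.

Cut this block into windows of length $L^2h_0^2$. If $\pm S\ge0$ throughout a window, then $\phi(S(n)/h_0)\le2\psi_\pm(S(n)/h_0)$ on that window. By \eqref{key} and \eqref{stable}, all such windows together contribute $O(U^8/K)=o(1/U)$ to $\ell(h_0)$.

The windows on which $S$ takes both signs must therefore contribute $\gg1/U$. Each of them contributes $O(L^2h_0/\sqrt x)$, and each contains a sign change. Thus
\[V_f(N)\gg\frac{\sqrt x}{UL^2h_0}\gg N^{1/2-2\ep}.\]
Since $\ep$ is arbitrary and $C$ does not depend on it, Theorem \ref{general} follows.\qed

\end{document}
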